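\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\tH}{\widetilde{\mathbb H}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sT}{\mathsf T}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\done}{\hfill\rule{6pt}{6pt}\medskip}

\title{Knight moves in the link homology of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Knight Move Conjecture of Bar-Natan, Garoufalidis and Khovanov says that the rational Khovanov homology of a knot consists of two generators in homological degree zero and of pairs of generators whose bidegrees differ by $(1,4)$. It is false in general. We prove it for all torus knots, and more generally for all positive Coxeter knots. We also prove its analogue for $sl(N)$ homology, for every $N\ge2$, and show that such a knot of genus $g$ has at least $(N-1)g$ knight move pairs.

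\medskip
\noindent\textbf{Key-words:} Khovanov homology, $sl(N)$ homology, torus knot, knight move, affine Grassmannian
\end{abstract}

\section{Introduction}

The Khovanov homology of a general torus knot has not been computed. In this paper we establish a pattern that it obeys in all homological degrees, for any number of strands and twists.

\subsection{Brief historical review of the knight move}

The first tables of Khovanov homology led Bar-Natan, Garoufalidis and Khovanov to conjecture that the Poincar\'e polynomial of every knot has the form
\begin{equation}\label{kmc}
q^{s}(q+q^{-1})+(1+tq^4)R(t,q),
\end{equation}
where $R$ has nonnegative coefficients \cite[Conjecture 1]{BN}. Lee proved this for alternating knots \cite{Lee}. It was later proved for quasi-alternating knots \cite{MO}, for knots of unknotting number at most two \cite{AD}, and for closed 3-braids \cite{Sch}. Manolescu and Marengon found a counterexample to the general statement \cite{MM}.

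These results do not reach torus knots on more than three strands. Sto\v si\'c showed in his thesis \cite{St} that $T_{m,n}$ is homologically thick for $m,n\ge3$. He also computed its homology in low degrees and proved that it stabilizes as $m\to\infty$. Gorsky, Oblomkov and Rasmussen studied the knight move in their algebraic model of the stable homology, subject to further conjectures \cite[Section 3.4]{GOR}.

\subsection{Link homology of torus knots}

Let $P_N(K)$ be the Poincar\'e polynomial of the rational $sl(N)$ homology of $K$. We use the gradings of \cite{St}, so $N=2$ gives Khovanov homology with $q$ inverted. The main result is the following.

\medskip
\noindent\textbf{Corollary \ref{torus}:} \textit{For all $N\ge2$ and all coprime $m,n\ge1$ there is a Laurent polynomial $R$ with nonnegative coefficients such that}
$$P_N(T_{m,n})=q^{(1-N)(m-1)(n-1)}[N]+(1+tq^{-2N})R(t,q).$$
\textit{In particular, every torus knot satisfies the Knight Move Conjecture.}

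\medskip
We prove this for all positive Coxeter knots $K_\tau$, a family indexed by arbitrary partitions $\tau$ (Theorem \ref{main}). Theorem \ref{count} adds the bound $R(1,1)\ge (N-1)g$, where $g$ is the genus.

The proof has two parts. First we express the homology of $K_\tau$ through logarithmic forms on a smooth projective variety, with the differential given by contraction with a nilpotent matrix $e$. This description has a third grading $w$. Then we deform $e$ to a matrix $\varphi$ with $\varphi^N=u$, and prove that $uw$ acts by zero on the deformed homology. Consequently the part with $w\ne0$ splits into knight moves. The part with $w=0$ has dimension $N$.

The first part starts from the link homology of Cautis and Kamnitzer \cite{CK1,CK2}. It is modelled on the description of Coxeter links by line bundles on flag Hilbert schemes in \cite{GNR,OR1}, and on its $gl(N)$ version in \cite{OR2}. The relation between Jucys--Murphy braids and line bundles comes from affine braid group actions \cite{BR}, and Lemma \ref{koszul} imitates the resolution of the diagonal of a quiver variety \cite{Na}. The main new ingredient is the second part.

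We prove the conjecture in its original form (\ref{kmc}). We do not identify our deformation with those of Lee and Gornik \cite{Lee,Go}, and we do not obtain a closed formula for $R$.

\subsection{Organization of the paper}

Section \ref{notation} fixes conventions and recalls the Cautis--Kamnitzer construction. Section \ref{logs} gives the description by logarithmic forms, and Section \ref{rotation} treats the deformation. The main theorem is proved in Section \ref{result}. In Section \ref{further} we estimate the number of knight moves.

\section{Notation and Definitions}\label{notation}

\subsection{Braids}

Let $n\ge2$ and let $\tau=(\tau_1\ge\dots\ge\tau_{n-1}\ge\tau_n=0)$ be a partition. Put
$$J_i=\sigma_{i-1}\cdots\sigma_1\sigma_1\cdots\sigma_{i-1},\qquad
\beta_\tau=\sigma_{n-1}\cdots\sigma_1\prod_{i=2}^nJ_i^{\tau_{i-1}-\tau_i}.$$
The closure of $\beta_\tau$ is the \textit{positive Coxeter knot} $K_\tau$. It is a positive braid knot of genus $|\tau|=\sum\tau_i$. If $m,n$ are coprime and
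\begin{equation}\label{taumn}
\tau_i=\lfloor (n-i)m/n\rfloor,
\end{equation}
then $K_\tau=T_{m,n}$. See \cite{GL} and \cite[Section 1.2]{CGHM}, where the partition is transposed.

\subsection{Khovanov--Rozansky homology}

Fix $N\ge2$. We write $\mathcal H_N$ for the unreduced $sl(N)$ homology of \cite{KR} with complex coefficients; its ranks are the rational ones. The unknot has Poincar\'e polynomial $[N]=q^{N-1}+q^{N-3}+\dots+q^{1-N}$, and the positive trefoil has
\begin{equation}\label{trefoil}
q^{2-2N}[N]+t^2q^{-2N-1}[N-1](1+tq^{-2N}).
\end{equation}
Taking the mirror image inverts $t$ and $q$. For a positive braid knot of genus $g$, the reduction to $\sigma_1\cdots\sigma_{n-1}$ in \cite[Section 5.4]{St} gives
\begin{equation}\label{hzero}
q\dim\mathcal H_N^0=q^{2g(1-N)}[N].
\end{equation}

\subsection{Varieties of lattices}

A lattice means a $\C[[z]]$-lattice in $\C((z))^N$, and $L_0=\C[[z]]^N$. Let $Y$ be the variety of chains
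$$L_0\subset L_1\subset\dots\subset L_n,\qquad \dim L_i/L_{i-1}=1.$$
It is an iterated $\PP^{N-1}$-bundle of dimension $n(N-1)$. The divisor $D_i=\{zL_{i+1}\subset L_{i-1}\}$ is a relative hyperplane in step $i+1$. Hence $D=D_1+\dots+D_{n-1}$ has simple normal crossings. Put $D_\tau=\sum\tau_iD_i$.

The group $SL_N$ acts on $Y$, and so does the loop rotation, whose generator we take to be $\theta=z\partial_z+1$. In terms of matrix units, put
$$e=\sum_{i<N}\mathsf e_{i,i+1},\qquad f=\mathsf e_{N,1},\qquad
\rho=\mathrm{diag}\big(\tfrac{N-1}2,\tfrac{N-3}2,\dots,\tfrac{1-N}2\big).$$
Then $e$ has $\rho$-weight $1$, $f$ has $\rho$-weight $1-N$, and $e+uf$ has characteristic polynomial $x^N-u$.

Let $E_i$ be the line bundle $L_i/L_{i-1}$ with its $\theta$-weights raised by $i-1$. The map $z:E_{i+1}\to E_i$ is then equivariant, so $\cO(D_i)=E_iE_{i+1}^{-1}$ equivariantly.

Elements of $sl_N$ define vector fields tangent to every $D_i$. We put
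$$\HH(\tau)=\HH^*\big(Y,\ \Omega^\bullet_Y(\log D)(D_\tau),\ \iota_e\big),$$
where $p$-forms are placed in degree $-p$ and $\iota$ denotes contraction. A class in $H^{p'}(\Omega_Y^p(\log D)(D_\tau))$ with $\theta$-weight $-w$ and $\rho$-weight $\nu$ is given the three degrees
$$\kappa=p'-p,\qquad b=\nu+p,\qquad w.$$
The differential raises $\kappa$ by one and preserves $b$ and $w$.

\subsection{Link homology via coherent sheaves}

Let $Z$ be the variety of chains
$$L_0\subset\dots\subset L_n=L'_n\supset L'_{n-1}\supset\dots\supset L'_0$$
with one-dimensional steps, and let $A\cong Y$ be the subvariety where $L'_i=L_i$ for all $i$. We keep the names $E_i$ and $D_i$ on $Z$. For $1\le i<n$, let $C_i\subset Z\times Z$ consist of the pairs of chains which agree except possibly at $L_i$, with projections $p_1,p_2$. Put $\sT_i=p_{2*}p_1^*$. All functors are derived.

\begin{theorem}[\cite{CK2}, \cite{Ca}, {\cite[Theorem A]{MW}}]\label{ck}
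The $\sT_i$ are equivalences. For a braid word $\beta$, let $\sT_\beta$ be the composite obtained by substituting $\sT_i^{-1}$ for $\sigma_i$. Then $\Ext_Z(\cO_A,\sT_\beta\cO_A)$ is the $sl(N)$ homology of the closure of $\beta$, up to mirror image. The part of $\Ext^c$ of $\theta$-weight $\lambda$ has homological degree $-c-2\lambda$ and $q$-degree $2\lambda$, up to overall shifts. Each shift is a function of $n$ plus a fixed multiple of the writhe.
\end{theorem}

In the notation of \cite{CK2}, $Z$ is the variety with labels $(1^n,(N-1)^n)$, where $L'_{n-k}=z^kL_{n+k}$. The nested cups give $\cO_A$ twisted by a power of $\det(L_n/L_0)$, which commutes with the $\sT_i$, and caps are adjoint to cups up to shift. Sources differ in the sign of the $q$-grading. The sign above is the one compatible with (\ref{trefoil}).

\section{Coxeter knots and logarithmic forms}\label{logs}

In this section we prove the following theorem.

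\begin{theorem}\label{model}
Up to mirror image, $\mathcal H_N(K_\tau)\cong\HH(\tau)$. The summand $\HH^{\kappa,b,w}(\tau)$ has homological degree $2w-\kappa$ and $q$-degree $-2w-2b+\mathrm{const}$.
\end{theorem}

\subsection{The crossing functors}

The correspondence $C_i$ is the divisor $\Delta+\Delta'$ in the $\PP^1$-bundle $\PP(L_{i+1}/L_{i-1})\to Z$. Here $\Delta$ is the diagonal and $\Delta'$ is the preimage of $D_i$. Mark bundles from the second factor by a tilde. Up to a character of $\theta$ we have $\cO(-\Delta)=\tilde E_iE_{i+1}^{-1}$, and the adjunction formula gives $\omega_{p_1}=\tilde E_iE_{i+1}^{-1}$ equivariantly. The inverse of $\sT_i$ is its adjoint, which has kernel $\omega_{p_1}$. Therefore, as kernels,
\begin{equation}\label{affine}
\sT_i\circ E_i\circ\sT_i\cong E_{i+1},
\end{equation}
where a line bundle stands for tensoring with it.

\begin{lemma}\label{trivial}
The group $SL_N$ acts trivially on $\Ext_Z(\cO_A,\sT_\beta\cO_A)$.
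\end{lemma}

\pf All tangle kernels of \cite{CK2} are $SL_N$-equivariant. In each isotopy move, one side is composed of invertible kernels and a shifted line bundle on a connected smooth projective variety. The space of maps between the two sides is thus one-dimensional, so $SL_N$ fixes the isomorphism. Hence the representation in the lemma is a link invariant.

For $n=1$ we have $A=\PP^{N-1}$ with normal bundle $\Omega^1$, and $SL_N$ acts trivially on $H^*(\PP^{N-1},\Omega^\bullet)$. So the lemma holds for the unknot, and hence for unlinks. Up to characters of $\theta$ there are exact sequences
$$0\to\mathcal U\to\cO_{C_i}\to\cO_\Delta\to0,\qquad
0\to\cO_\Delta\to\omega_{p_1}\to\mathcal U\to0,$$
with $\mathcal U=\cO_{\Delta'}(-\Delta)$. Consider the three braids of a skein triple. If the lemma holds for the smoothed braid and for one of the other two, these sequences give it for the third. Any closed braid becomes an unlink after crossing changes, so induction on the length of $\beta$ completes the proof.\done

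Let $\Sigma\subset Z$ be the locus $L'_0=L_0$. It is the quotient, by a free action of $GL_n$, of an open subset of $\mathrm{St}\times\Hom(\C^n,\C^N)$, where $\mathrm{St}$ is the Steinberg variety, of dimension $n^2-n$. Thus $\dim\Sigma\le n(N-1)$. Define the subscheme
$$A_c=\{L'_0=L_0,\ \ L'_{i-1}\subset L_i\text{ for all }i\}\subset\Sigma .$$

\begin{lemma}\label{coxeter}
$\sT_1\sT_2\cdots\sT_{n-1}\cO_A\cong\cO_{A_c}$.
\end{lemma}

\pf Let $A^k\subset A_c$ be given by $L'_i=L_i$ for $i<k$, so that $A^n=A$ and $A^1=A_c$. Suppose that $A^{k+1}$ is Cohen--Macaulay of pure dimension $n(N-1)$. The scheme $A^{k+1}\times_ZC_k$ is cut out by one equation in a $\PP^1$-bundle over $A^{k+1}$. The map $p_2$ identifies it with $A^k$; the first chain is recovered by replacing $L_k$ with $L'_k$. Since $\dim A^k\le n(N-1)$, the equation is not a zero divisor. So $A^k$ is again Cohen--Macaulay of pure dimension $n(N-1)$, and $\sT_k\cO_{A^{k+1}}=\cO_{A^k}$.\done

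\subsection{A Koszul resolution}

Put $\Pi=z^{-1}\C[z^{-1}]^N$. Let $Z^\circ\supset\Sigma$ be the open set where $L'_0\oplus\Pi=\C((z))^N$. On $Z^\circ$ the rank $n$ bundle $V=L_n\cap\Pi$ has two complete flags, $F_i=L_i\cap\Pi$ and $F'_i=L'_i\cap\Pi$. We use the following maps:
\begin{itemize}
\item $y,y':V\to V$ are induced by $z$ through $V\cong L_n/L_0$ and $V\cong L_n/L'_0$;
\item $r:V\to\C^N$ is the coefficient of $z^{-1}$;
\item $a:\C^N\to V$ projects constant vectors to $\Pi$ along $L'_0$.
\end{itemize}
Since $zv=yv+r(v)$ for $v\in V$, we have
\begin{equation}\label{yy}
y'=y+ar,\qquad\text{and hence}\qquad \tr(ar)=0 .
\end{equation}
No nonzero $y$-stable subspace is contained in $\ker r$.

Define $\mu=\tr(era)$. This function depends only on $L'_0$. It has $\theta$-weight $1$ and $\rho$-weight $1$.

\begin{lemma}\label{koszul}
There are an equivariant vector bundle $\cT$ on $Z^\circ$, an invariant map $s:\cT\to\cO$ and a section $s'$ of $\cT$ such that:
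\begin{enumerate}
\item[(a)] $s$ is a regular section of $\cT^\vee$ with zero scheme $A_c$, and $s(s')=\mu$;
\item[(b)] there is an isomorphism $T_Y(-\log D)\cong\cT|_A$ which raises $\theta$-weights by one and sends the vector field $e$ to $s'$.
\end{enumerate}
\end{lemma}

\pf Let $\fn_k$ be the bundle of endomorphisms of $V$ sending each $F_i$ into $F'_{i-k}$. Define $\cT$ as the cokernel of
\begin{equation}\label{present}
\fn_1\oplus\cO\to\fn_2\oplus\Hom(V,\C^N),\qquad (g,c)\mapsto(y'g-gy,\ rg+cr).
\end{equation}
This map is injective on fibres. Indeed, let $(g,c)$ be in the kernel. If $c\ne0$, then $\ker g$ is a $y$-stable subspace of $\ker r$ containing $F_1$, which is impossible. If $c=0$, the image of $g$ is a $y'$-stable subspace of $\ker r$. There $y'=y$, so $g=0$. Hence $\cT$ is a vector bundle of rank $n(N-1)$.

Put $s(\eta,\xi)=\tr(a\xi)-\tr\eta$ and $s'=(0,er)$. By (\ref{yy}), $s$ kills the image of (\ref{present}), and $s(s')=\mu$. The map $s$ vanishes exactly where $a=0$ and the trace vanishes on $\fn_2=\sum_iF'_{i-1}\otimes F_i^\perp$. These are the equations of $A_c$. As $\dim Z=2n(N-1)$, the section is regular. This proves (a).

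On $A$ the two flags coincide and $y'=y$. The inclusion $V\subset\Pi$ is recovered from $(y,r)$ as $v\mapsto\sum_{k\ge0}z^{-k-1}ry^kv$. So $Y$ is the quotient of an open set of pairs $(y,r)\in\fn_1\times\Hom(\C^n,\C^N)$ by a free action of the Borel subgroup of $GL_n$, and $D_i$ has equation $y_{i,i+1}=0$. On this open set the logarithmic tangent bundle contains $\fn_2\oplus\Hom(\C^n,\C^N)$, with quotient $\cO^{n-1}$. The Borel subalgebra maps onto $\cO^{n-1}$ with kernel $\fn_1\oplus\C\cdot1$, and this kernel acts by (\ref{present}). This gives the isomorphism in (b). The weight shift comes from $y$ and $r$, which have $\theta$-weight one.\done

\subsection{Passing to a hypersurface}

Let $Z_0\subset Z^\circ$ be the hypersurface $\mu=0$.

\begin{lemma}\label{smooth}
The hypersurface $Z_0$ is smooth at each point of $\Sigma$ where $L_1$ is not $e$-stable. The function $\mu$ is not a zero divisor on $Z^\circ$, nor on the part of $C_i$ over $Z^\circ$.
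\end{lemma}

\pf Write $L_1=L_0+\C z^{-1}v$, and choose a covector $\xi$ with $\xi(v)=0$ and $\xi(ev)\ne0$. Over $\C[\varepsilon]/(\varepsilon^2)$, the matrix $1+\varepsilon z^{-1}v\otimes\xi$ preserves $L_1$. Apply it to every lattice of the chain except $L_0$. Along the resulting tangent vector $\mu=-\varepsilon\xi(ev)\ne0$, which proves the first claim.

At a general point of $A\cap D_i$ we may move $L'_0$ alone in this way, staying in $D_i$. So $\mu$ is nonzero on both components of the reduced scheme $C_i$.\done

\noindent\textbf{Proof} (of Theorem \ref{model}):
We work in the bounded derived category of coherent sheaves on $Z_0$ which are supported on $\Sigma$ and equivariant for $\theta$ and $\rho$. By Lemma \ref{smooth}, restricting $C_i$ to $\mu=0$ is a Tor-independent base change. It gives functors $\sT_i$ on this category which preserve perfect complexes and commute with push-forward to $Z^\circ$.

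Relation (\ref{affine}) still holds. To see this, push the kernel of $\sT_iE_i\sT_i$ forward from $Z_0\times Z_0$ to $Z^\circ\times Z^\circ$. We obtain the cone of $\mu$ on the original kernel, which is the sheaf $E_{i+1}$ on the diagonal of $Z_0$. Push-forward along a closed embedding is exact and fully faithful on sheaves, so the relation follows. In particular the $\sT_i$ are equivalences. Lemma \ref{coxeter} holds on $Z_0$ for the same reason.

We now compute $\mathsf X=\Ext_{Z_0}(\cO_A,\sT_{\beta_\tau}\cO_A)$ in two ways.

\medskip
\noindent\textit{First computation.} Let $\chi$ be the character with $\theta$-weight and $\rho$-weight $-1$. The long exact sequence of a hypersurface is
$$\cdots\to\mathsf X^{c-2}\otimes\chi\to\mathsf X^c\to\Ext_Z^c(\cO_A,\sT_{\beta_\tau}\cO_A)\to\mathsf X^{c-1}\otimes\chi\to\cdots$$
By Lemma \ref{trivial}, the first map is an isomorphism in every nonzero $\rho$-weight. Since $\mathsf X^c=0$ for $c\ll0$, the space $\mathsf X$ has no positive $\rho$-weights. It follows that, for $j\ge0$, its part of $\rho$-weight $-j$ is $\Ext_Z(\cO_A,\sT_{\beta_\tau}\cO_A)$ with $(c,\lambda)$ shifted by $(2j,-j)$.

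\medskip
\noindent\textit{Second computation.} The first coordinate of $\C^N$ gives a map $E_1\to\cO$ of $\theta$-weight zero. It is nonzero when $L_1/L_0$ is the unique $e$-stable line. By Lemma \ref{smooth}, the cone of $E_1\otimes\mathcal F\to\mathcal F$ is perfect for every object $\mathcal F$. So, modulo perfect complexes and up to a character of $\rho$, tensoring with $E_1$ is the identity. By (\ref{affine}), the braid $J_i$ then acts as tensoring with
$$E_1E_i^{-1}=\cO(D_1+\dots+D_{i-1}).$$
The scheme $Z_0$ is Gorenstein and $\Sigma$ is projective, so the total $\Ext$ into a perfect complex is finite-dimensional. By Lemma \ref{coxeter}, $\mathsf X$ therefore agrees with
\begin{equation}\label{second}
\Ext_{Z_0}(\cO_{A_c},\cO_A(D_\tau))
\end{equation}
in all sufficiently negative $\rho$-weights, up to a fixed shift of that weight.

The pair $(s,s')$ gives the Tate--Shamash resolution of $\cO_{A_c}$ on $Z_0$ (see \cite{Ei}). Its terms are $\Lambda^\bullet\cT$ tensored with divided powers of one variable, and its differential is the sum of contraction with $s$ and multiplication by $s'$. As $s|_A=0$, the group (\ref{second}) is the hypercohomology of
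$$\big(\Lambda^\bullet\cT^\vee|_A(D_\tau)\otimes\C[\chi],\ \chi\,\iota_{s'}\big),$$
with $\cT^\vee$ in degree $1$ and $\chi$ in degree $2$. The cohomology of $\Lambda^\bullet\cT^\vee|_A(D_\tau)$ is finite-dimensional, so inverting $\chi$ changes nothing in $\rho$-weight $-j$ for $j\gg0$. By Lemma \ref{koszul}(b), this weight space is $\HH(\tau)$.

In this weight space, a class of $\rho$-weight $\nu$ in $H^{p'}(\Omega_Y^p(\log D)(D_\tau))$ is multiplied by $\chi^{\nu+j}$. It has
$$c=p'+p+2(\nu+j)=\kappa+2b+2j,\qquad \lambda=-w-p-(\nu+j)=-w-b-j.$$
Comparing the two computations gives $-c-2\lambda=2w-\kappa$ and $2\lambda=-2w-2b+\mathrm{const}$.

Finally, the homological shift in Theorem \ref{ck} is zero. For the trivial braid, the identity of $\cO_A$ is a nonzero class with $c=\lambda=0$. For $\sigma_1$ on two strands, so is the restriction $\cO_{A_c}\to\cO_A$. Both closures are unlinks, whose homology lies in degree zero.\done

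\section{The deformed complex}\label{rotation}

Define the $\C[u]$-module
$$\tH(\tau)=\HH^*\big(Y,\ \Omega^\bullet_Y(\log D)(D_\tau)[u],\ \iota_{e+uf}\big).$$
It is triply graded, with $u$ in degree $(\kappa,b,w)=(0,N,0)$.

\begin{theorem}\label{kill}
Multiplication by $u$ is zero on $\tH^{\kappa,b,w}(\tau)$ whenever $w\ne0$.
\end{theorem}

We show that $u\theta$ acts trivially, removing one step of the tower $Y$ at a time. The operator $\theta$ need not preserve the intermediate lattices. We replace it by a class of operators obtained by averaging over conjugation by $\varphi=e+uf$, and this class survives each step.

\subsection{Averaged connections}

Let $S$ be an algebraic stack of finite type over $\C$, and put $\cO_M=\cO_S[z]/(z^M)$. A \textit{datum of level $M$} over $S$ consists of:
\begin{itemize}
\item a locally free $\cO_M$-module $W$ of rank $N$;
\item a corank one subbundle $h$ of $W_0=\ker(z:W\to W)$;
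\item a function $u$ on $S$ and an $\cO_M$-linear map $\varphi:W\to W$ with $\varphi h\subset h$ and $\det(x-\varphi)=x^N-u$.
\end{itemize}
A \textit{connection} is an $\cO_S$-linear map $\nabla:W\to W$ together with a function $\gamma$ on $S$ such that $[\nabla,z]=\gamma z$. Connections with $\gamma=1$ exist locally. Put
$$\nabla^\natural=\sum_{i=0}^{N-1}\varphi^i\,\nabla\,\varphi^{N-i}.$$
Since $\varphi^N=u$ commutes with $\nabla$, we have
\begin{equation}\label{average}
[\nabla^\natural,\varphi]=0,\qquad[\nabla^\natural,z]=Nu\gamma z .
\end{equation}
A connection with $\gamma=0$ is an $\cO_M$-linear map $B$. In that case
\begin{equation}\label{cayley}
B^\natural=\psi_B(\varphi),\qquad\text{where}\quad\psi_B(x)=\sum_{i=0}^{N-1}\tr(B\varphi^i)\,x^{N-i}.
\end{equation}
To obtain this, differentiate the Cayley--Hamilton identity at $\varphi$ in the direction $B$, using $\mathrm{adj}(x-\varphi)=\sum_i\varphi^ix^{N-1-i}$, and multiply by $\varphi$ on the right.

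Let $\cJ$ be the sheaf of pairs $(\nabla,\psi)$ with $\psi\in\cO_M[x]/(x^N-u)$, modulo the pairs $(B,-\psi_B)$. It is an extension of $\cO_S$ by $\cO_M[x]/(x^N-u)$. So it is a vector bundle, and it commutes with base change. By (\ref{cayley}), a section $\zeta=(\nabla,\psi)$ of $\cJ$ acts on $W$ by the well-defined operator $\nabla^\natural+\psi(\varphi)$.

Any endomorphism of $W_0$ extends locally to an $\cO_M$-linear map. Hence $\zeta$ has local representatives with $\nabla|_{W_0}=0$, which we call \textit{normalized}. In particular $\zeta$ acts on $W_0$ as a polynomial in $\varphi$, and preserves $h$.

For $k<M$, let $\pi:Y_k(W)\to S$ be the space of flags of subbundles $0=F_0\subset\dots\subset F_k\subset W$ with $\mathrm{rank}\,F_i=i$ and $zF_i\subset F_{i-1}$. For $k\ge1$ it has the divisors $D_0=\{F_1\subset h\}$ and $D_i=\{zF_{i+1}\subset F_{i-1}\}$, $1\le i<k$. For arbitrary integers $\tau_0,\dots,\tau_{k-1}$, put
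$$\cK(W)=\Big(\Omega^\bullet_{Y_k(W)/S}\big(\log{\textstyle\sum} D_i\big)\big({\textstyle\sum}\tau_iD_i\big),\ \iota_\varphi\Big).$$
Write $[\varepsilon]$ for base change to $\C[\varepsilon]/(\varepsilon^2)$. By (\ref{average}), the automorphism $1+\varepsilon\zeta$ of $W[\varepsilon]$ commutes with $\varphi$ and conjugates $z$ to a unit multiple of $z$. It therefore acts on $Y_k(W)[\varepsilon]$, preserves the divisors, and acts on $\pi_*\cK(W)[\varepsilon]$.

\begin{proposition}\label{identity}
For every datum, every $k<M$ and every section $\zeta$ of $\cJ$, the automorphism $1+\varepsilon\zeta$ acts as the identity on $\pi_*\cK(W)[\varepsilon]$ in the derived category of $S[\varepsilon]$.
\end{proposition}

The proof needs one dimension estimate.

\begin{lemma}\label{dimension}
Consider quadruples $(\varphi,h,\ell,u)$, where $\varphi\in gl_N(\C[z]/z^M)$, $h$ is a hyperplane and $\ell$ is a line in $\C^N$, and $u\in\C$. Impose the following $NM+2(N-1)$ equations: $\det(x-\varphi)=x^N-u$; $\varphi(0)h\subset h$; and $\varphi(0)$ acts on $\ell$ by its eigenvalue on $\C^N/h$. These equations define a local complete intersection of codimension $NM+2(N-1)$.
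\end{lemma}

\pf Put $\delta=(N^2-N)M$. We must show that the solution set has dimension at most $\delta+1$. For fixed $u\ne0$, the matrices $\varphi$ form a conjugacy class of dimension $\delta$, and each has finitely many $h$ and $\ell$.

Let $u=0$. By \cite[Theorem 3.4.7]{BKV}, the characteristic polynomial is a flat map from $\{\varphi:\varphi(0)\text{ is upper triangular}\}$ to $\C^{NM}$. So the pairs consisting of $\varphi$ with $\det(x-\varphi)=x^N$ and a complete flag preserved by $\varphi(0)$ form a variety of dimension $\delta$.

Suppose that $\dim\ker\varphi(0)=d+1$. Every complete flag in the kernel extends to an invariant flag, so such $\varphi$ form a set of dimension at most $\delta-d(d+1)/2$. The choice of $h\supset\mathrm{im}\,\varphi(0)$ and $\ell\subset\ker\varphi(0)$ adds $2d$, and $2d-d(d+1)/2\le1$ for every integer $d$.\done

\noindent\textbf{Proof} (of Proposition \ref{identity}):
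We use induction on $k$. For $k=0$ the complex is $\cO_S$, with the trivial action.

Let $k\ge1$. The map $\pi$ is smooth and projective, so the complex and its automorphism commute with base change. We may therefore take $S$ to be the stack of all data of level $M$ together with a section of $\cJ$. It is a vector bundle over the quotient of the scheme of triples $(\varphi,h,u)$ by $GL_N(\C[z]/z^M)$.

Project $Y_k(W)$ to $\PP(W_0)$ by $\ell=F_1$. Let $\alpha$ be the eigenvalue of $\varphi$ on $W_0/h$. The logarithmic tangent bundle of $(\PP(W_0),D_0)$ is $\Hom(\ell,h)$, and the vector field of $\varphi$ is its section $(\varphi-\alpha)|_\ell$. By Lemma \ref{dimension}, this section is regular. Let $X$ be its zero locus, with projection $\pi_X:X\to S$. Over $X$ put
$$W^+=\{v\in W:z^{M-1}v\in\ell\}/\ell,\qquad h^+=W_0/\ell .$$
Choose a local basis $v_1,\dots,v_N$ of $W$ such that $z^{M-1}v_1$ spans $\ell$. Then $W^+$ is free over $\cO_X[z]/(z^{M-1})$ on $v_1,zv_2,\dots,zv_N$. Thus an $\cO_M$-linear map preserving $\ell$ has the same characteristic polynomial on $W$ and on $W^+$, modulo $z^{M-1}$. In particular, $(W^+,h^+,u,\varphi)$ is a datum of level $M-1$.

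A normalized representative of $\zeta$ induces a pair $(\nabla,\psi)$ on $W^+$. Two normalized representatives differ by $(B,-\psi_B)$ with $B|_{W_0}=0$, and $\tr(B\varphi^i)$ is the same on $W$ and $W^+$ modulo $z^{M-1}$. So $\zeta$ induces a global section $\zeta^+$ of the bundle $\cJ$ of $W^+$.

We have $Y_k(W)\times_{\PP(W_0)}X=Y_{k-1}(W^+)$, and $D_{i+1}$ restricts to the divisor $D_i$ of $W^+$. Write $\pi^+$ for its projection to $X$. Locally, $\cK(W)$ is the tensor product of the Koszul complex of the regular section defining $X$ and a Koszul complex in the fibre directions. Restriction to relative forms over $X$ is therefore a quasi-isomorphism, and
\begin{equation}\label{step}
\pi_*\cK(W)\cong\pi_{X*}\big(\cO(\tau_0D_0)|_X\otimes\pi^+_*\cK(W^+)\big),
\end{equation}
where $\cK(W^+)$ is formed with $\tau_1,\dots,\tau_{k-1}$. This restriction commutes with $1+\varepsilon\zeta$.

On $W_0$ the operator $\zeta$ is a polynomial in $\varphi$. Over $X$ it thus acts on $\ell$ and on $W_0/h$ by the same scalar. Hence $1+\varepsilon\zeta$ is the identity on $X[\varepsilon]$ and on the line bundle $\cO(D_0)|_X=\Hom(\ell,W_0/h)$. On $\pi^+_*\cK(W^+)[\varepsilon]$ it acts as $1+\varepsilon\zeta^+$, which is the identity by induction. So it is the identity on (\ref{step}).\done

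\noindent\textbf{Proof} (of Theorem \ref{kill}):
Take $S=\mathrm{Spec}\,\C[u]$, $W=(z^{-n-1}L_0/L_0)\otimes\cO_S$, $\varphi=e+uf$ and $\zeta=(\theta,0)$. The connection $\theta$ is normalized and commutes with $\varphi$, so $\zeta$ acts on $W$ as $Nu\theta$.

We have $Y\times S=Y_n(W)$, except that there is no $h$ and no $D_0$. In the first step, let $X\subset\PP^{N-1}\times S$ be the zero scheme of the ordinary vector field of $\varphi$. It is a curve, so this section is regular. The construction of $(W^+,h^+,\zeta^+)$ and the isomorphism (\ref{step}) apply unchanged, without the factor $\cO(\tau_0D_0)$.

Proposition \ref{identity} for $W^+$ now shows that $1+\varepsilon Nu\theta$ acts as the identity on $\tH(\tau)[\varepsilon]$. On the part of degree $w$ it acts as $1-\varepsilon Nuw$. Hence $uw=0$.\done

\section{The main result}\label{result}

\begin{theorem}\label{main}
For every partition $\tau$ and every $N\ge2$ there is a Laurent polynomial $R_\tau$ with nonnegative coefficients such that
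$$P_N(K_\tau)=q^{2|\tau|(1-N)}[N]+(1+tq^{-2N})R_\tau(t,q).$$
\end{theorem}

\begin{corollary}\label{torus}
Every positive torus knot $T_{m,n}$ has such a decomposition, with $2|\tau|=(m-1)(n-1)$. Every torus knot satisfies (\ref{kmc}).
\end{corollary}

\noindent\textbf{Proof} (of Corollary \ref{torus}):
The case $n=1$ is the unknot. Otherwise take $\tau$ as in (\ref{taumn}). For $N=2$, inverting $q$ gives (\ref{kmc}), and that form is preserved by mirror image.\done

\noindent\textbf{Proof} (of Theorem \ref{main}):
By Theorem \ref{kill}, for $w\ne0$ the long exact sequence of multiplication by $u$ breaks into short exact sequences
\begin{equation}\label{pairs}
0\to\tH^{\kappa,b,w}(\tau)\to\HH^{\kappa,b,w}(\tau)\to\tH^{\kappa+1,b-N,w}(\tau)\to0 .
\end{equation}
So each basis vector of $\tH^{\kappa,b,w}(\tau)$ contributes two classes to $\HH(\tau)$, in degrees $(\kappa,b,w)$ and $(\kappa-1,b+N,w)$. In the gradings of Theorem \ref{model}, they contribute a monomial times $1+tq^{-2N}$. The next lemma treats $w=0$, by the weight argument of Teleman \cite{Te}.

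\begin{lemma}\label{pawn}
The part of $\HH(\tau)$ with $w=0$ has dimension $N$. It lies in $\kappa=0$ and has one generator for each $b=0,\dots,N-1$.
\end{lemma}

\pf Stratify $Y$ by the component of the $\theta$-fixed locus to which a point flows as the loop rotation parameter tends to $0$. The open stratum is $Y\setminus D$. It is an affine bundle over the fixed component $P\cong\PP^{N-1}$ of chains $L_i=L_0+\C[[z]]z^{-i}v$ with $v\in\C^N$.

Consider a fixed point in $D$. Since $L_k\subset z^{-k}L_0$, each $E_k$ has weight at least $0$ there, and $E_1$ has weight $0$. Hence
$$\cO(D_\tau)=\prod_k(E_1E_k^{-1})^{\tau_{k-1}-\tau_k}$$
has weight at most $0$. Let $i$ be the least index such that the point lies in $D_i$. Then $L_i=L_0+\C[[z]]z^{-i}v$ and $L_{i+1}=L_i+\C z^{-1}v'$. So $E_i$ has weight $0$, $E_{i+1}$ has weight $i$, and $\cO(D_i)$ has weight $-i$.

Let $\mathcal N$ be the normal bundle of the stratum through this point. Its weights are the negative weights of the tangent space. The weights of $\Omega_Y^1(\log D)$ are those of $\Omega_Y^1$, with the conormal weights of the divisors through the point replaced by zero. The positive weight $i$ is among those replaced. It follows that all weights of
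$$\Omega^p_Y(\log D)(D_\tau)\otimes\det\mathcal N\otimes\mathrm{Sym}\,\mathcal N$$
at the point are negative. Functions along the fibres of the stratum have weights at most $0$. The local cohomology of $\Omega^p_Y(\log D)(D_\tau)$ along the stratum is computed from a filtration with these graded pieces, so it has only negative weights.

Therefore, in weight zero, restriction gives isomorphisms
$$H^*(Y,\Omega^p_Y(\log D)(D_\tau))_0\cong H^*(Y\setminus D,\Omega^p)_0\cong H^*(P,\Omega^p_P).$$
They commute with $\iota_e$, because $e$ is tangent to $P$. The complex $(\Omega_P^\bullet,\iota_e)$ resolves the zero scheme of $e$, whose coordinate ring is $\C[x]/(x^N)$ with $x$ of $\rho$-weight $1$.\done

We return to the theorem. By Lemma \ref{pawn} and Theorem \ref{model}, the part with $w=0$ contributes $q^s[N]$ in homological degree zero, for some $s$. Thus the Poincar\'e polynomial of $K_\tau$ or of its mirror image has the form $q^s[N]+(1+tq^{-2N})R$, where $R$ has nonnegative coefficients. This form is preserved when $t$ and $q$ are both inverted, so $P_N(K_\tau)$ has it too. Formula (\ref{hzero}) then gives the exponent $2|\tau|(1-N)$.\done

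\section{Further results}\label{further}

The third grading also gives a signed count of the knight moves, with one term for each box of $\tau$.

\begin{theorem}\label{count}
For $w\ne0$,
$$\sum_{\kappa,b}(-1)^\kappa\dim\tH^{\kappa,b,w}(\tau)=(N-1)\cdot\#\{(i,j):1\le j\le\tau_i,\ ij=w\}.$$
In particular $R_\tau(1,1)\ge(N-1)|\tau|$, and
$$\dim\mathcal H_N(T_{m,n})\ge N+(N-1)(m-1)(n-1).$$
\end{theorem}

\pf Let $G_\tau(x,y)=\sum(-1)^\kappa x^by^w\dim\HH^{\kappa,b,w}(\tau)$. Let $Q_\tau$ be the same sum for $\tH(\tau)$, taken over $w\ne0$. By (\ref{pairs}) and Lemma \ref{pawn},
$$G_\tau=\frac{1-x^N}{1-x}+(1-x^N)Q_\tau .$$
The empty partition gives the unknot, so $Q_\emptyset=0$.

Let $\tau'$ be a partition obtained from $\tau$ by increasing $\tau_i$ from $j-1$ to $j$. Restriction to $D_i$ and the residue sequence give $G_{\tau'}-G_\tau=(1-x)G'$. Here $G'$ is the graded Euler characteristic of
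$$\Omega^\bullet_{D_i}\big(\log{\textstyle\sum_{k\ne i}}D_k\big)(D_{\tau'}).$$
We may compute $G'(1,y)$ using the differential $\iota_{e+f}$.

The matrix $e+f$ has $N$ distinct eigenvalues. Its fixed chains correspond to the sequences $(\alpha_1,\dots,\alpha_n)$ of its eigenvalues on the $L_k/L_{k-1}$. Such a chain lies in $D_k$ exactly when $\alpha_k\ne\alpha_{k+1}$, and then the residue of the vector field along $D_k$ is nonzero. The zeros of the logarithmic vector field on $D_i$ are therefore the $N(N-1)$ chains with
$$\alpha_1=\dots=\alpha_i\ne\alpha_{i+1}=\dots=\alpha_n.$$
They are simple zeros, as $e+f$ is semisimple. By the proof of Lemma \ref{pawn}, $\cO(D_{\tau'})$ has $\theta$-weight $-ij$ at each of them.

Hence $G'(1,y)=N(N-1)y^{ij}$, and so $Q_{\tau'}(1,y)-Q_\tau(1,y)=(N-1)y^{ij}$. Summing over the boxes gives the formula. The inequalities follow from (\ref{pairs}).\done

The variable $u$ has the same degree as the parameter in the deformations of Lee and Gornik. This suggests the following statement, which we have not proved.

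\begin{conjecture}
After the regrading of Theorem \ref{model}, the $\C[u]$-module $\tH(\tau)$ is the deformed $sl(N)$ homology of $K_\tau$ or of its mirror image for the polynomial $x^N-u$.
\end{conjecture}

By Theorem \ref{kill}, the conjecture would imply that the Lee and Gornik spectral sequences of $K_\tau$ collapse after their first differential.

\end{document}
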